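\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{A Weiszfeld-type algorithm with a universal linear rate\\ for geometric medians in Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

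\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the weighted geometric median of $m$ points in a Hadamard space, possibly under a convex constraint. The objective is in general neither smooth nor strongly convex, and we impose \emph{no} condition on the dimension, on a lower curvature bound or on the position of the points. We introduce a randomised method, \emph{SEW}, which extrapolates the vector of distances to the data and then returns to the space by Weiszfeld steps. Its function values converge linearly in expectation, at a rate which is an absolute constant. Hence $\cO(\log\frac1\eps)$ weighted barycentres and $\cO(m\log\frac1\eps)$ distances and geodesic points suffice for relative error $\eps$. On a Hadamard manifold with curvature at least $-\kappa$ this leads to $\cO(m(1+\sqrt{\kappa}f^{\ast})\log^2\frac1\eps)$ evaluations of the exponential map and its inverse, where $f^\ast$ is the mean distance of the data from the median. In $\R^n$ it leads to $\cO(mn\log\frac1\eps)$ arithmetic operations, improving the bound $\cO(mn\log^3\frac1\eps)$ of Cohen, Lee, Miller, Pachocki and Sidford.

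\medskip\noindent
\textbf{Keywords.} geometric median, Fermat--Weber problem, Hadamard space, Weiszfeld algorithm, extrapolation, linear convergence
\end{abstract}

\section{Introduction}
A geometric median minimises a weighted sum of distances to given points. It is the basic model of facility location and the standard robust substitute for the mean. Since its definition only requires a metric, it is also used for data in nonlinear spaces, such as positive definite matrices~\cite{FVJ} and phylogenetic trees~\cite{Bacak}. Both are instances of \emph{Hadamard spaces}.

The classical method in $\R^n$ is the \emph{Weiszfeld algorithm}~\cite{Weiszfeld}, which repeatedly computes a barycentre with weights inversely proportional to the current distances. Its worst-case rate is sublinear, see~\cite{BeckSabach} and Remark~\ref{rem:slow}. High accuracy in nearly linear time was first obtained in~\cite{CLMPS}, by a path-following method with running time $\cO(mn\log^3\frac1\eps)$. That method rests on the observation that the Hessian of a smoothed objective has at most one small eigenvalue, and it searches along the corresponding eigenvector.

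Less is known in curved spaces. Weiszfeld-like and subgradient methods on manifolds were studied in~\cite{FVJ,Yang}. In general Hadamard spaces one has \emph{proximal splitting}~\cite{Bacak,OhtaPalfia} and \emph{Busemann subgradient methods}~\cite{GLLN}, with $\cO(\eps^{-2})$ iterations (see~\cite{GLLN}). Weighted barycentres are used as an oracle in~\cite{CK}, where the Euclidean rates of subgradient and accelerated methods are recovered on Hadamard manifolds, independently of the curvature. For the median the resulting bounds are polynomial in $1/\eps$. Faster convergence is available in special spaces. There are cutting plane methods for cubical complexes~\cite{Cubical}, and an \emph{interior-point method} for hyperbolic space~\cite{HNW}. The number of Newton steps of the latter is logarithmic in $1/\eps$, but grows polynomially with $m$ and with the diameter of the data.

To our knowledge it has remained open whether the result of~\cite{CLMPS} is particular to Euclidean space, or whether in \emph{every} Hadamard space a median costs only polylogarithmically many barycentres. We show that $\cO(\log\frac1\eps)$ barycentres suffice, which also improves the Euclidean bound. In a Hadamard space there is no Hessian, and a geodesic may have many extensions or none. We therefore extrapolate in the linear space of distance vectors. If the objective is nearly affine along a geodesic of length $t$, then most distances to the data change by almost exactly $+t$ or $-t$. It is thus enough to find the signs, and these can be read off a crude approximation of the endpoint.

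Below we fix the problem, state the algorithm and list the results. Section~\ref{sec:prelim} contains the geometric inequalities we need. Linear convergence in general Hadamard spaces is proved in Section~\ref{sec:general}. In Section~\ref{sec:riem} we turn to manifolds and account for the cost of the barycentres.

\subsection{Problem description}
Let $(X,d)$ be a Hadamard space, $C\subseteq X$ a nonempty closed convex set, $a_1,\dots,a_m\in X$, and $w_1,\dots,w_m>0$ with $\sum_i w_i=1$. We study
\begin{equation}\label{problem}
\min_{x\in C} f(x):=\sum_{i=1}^m w_i\,r_i(x),\qquad\text{where } r_i(x):=d(x,a_i),
\end{equation}
and write $r(x):=(r_i(x))_{i=1}^m$. We fix a minimiser $x^\ast$, which need not be unique, and exclude the trivial case by assuming $f^\ast:=f(x^\ast)>0$. For $s\in\R^m_{++}$ let
\[
W(s):=\sum_{i=1}^m\frac{w_i}{s_i}\qquad\text{and}\qquad \bary(s):=\argmin_{z\in C}\sum_{i=1}^m\frac{w_i}{s_i}\,r_i(z)^2 .
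\]
For $C=X$ this is a weighted barycentre of the data, and the Weiszfeld step is $x\mapsto\bary(r(x))$. We access the space through three operations:
\begin{itemize}
\item computing the distance between two points;
\item computing a prescribed point of the geodesic between two points;
\item computing a point $\bary_\eta(s)\in C$ with $d(\bary_\eta(s),\bary(s))\le\eta$, for a given tolerance $\eta\ge0$.
\end{itemize}

\begin{remark}\label{rem:slow}
Let $C=X=\R$, $a_1=0$, $a_2=1$ and $w_{1,2}=\frac12\pm\eps$. On $(0,1)$ we have $f(x)-f^\ast=2\eps x$, and a Weiszfeld step multiplies $x/(1-x)$ by $w_2/w_1$. Started at $x=\frac12$, the classical method needs of the order of $1/\eps$ steps to reach the error $\eps/2$.
\end{remark}

\subsection{Algorithm}
We use the absolute constants
\[
\tau:=2^{-7},\qquad N:=224,\qquad M:=2^{14}\tau^{-5}.
\]
Maxima and signs of vectors are taken componentwise, with $\sgn(0):=1$, and $\one$ is the vector of ones. For $t>0$ and $\hat s\in\R^m$ put
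\[
T_t(\hat s):=\bary_\eta\big(\max\{\hat s,\tau^2t\one\}\big).
\]
The \emph{Sign-Extrapolated Weiszfeld algorithm} (SEW) starts from $x_0\in C$ and $R_0:=2f(x_0)$. Iteration $k\ge0$ consists of three steps.
\begin{enumerate}
\item For every $t\in\{(1-\tau)^hR_k : h=1,\dots,600\}$ do the following.
\begin{enumerate}
\item Set $v_0:=T_t(r(x_k)+t\one)$. Draw indices $j_1,\dots,j_N$ independently, with probabilities proportional to $w_j/(r_j(x_k)+t)$. For $\nu=1,\dots,N$ let $v_\nu$ be the point of the geodesic $[x_k,a_{j_\nu}]$ at distance $\min\{t,r_{j_\nu}(x_k)\}$ from $x_k$.
\item For $\sigma=\one$ and for each $\sigma=\sgn(r(v_\nu)-r(x_k))$, $\nu=0,\dots,N$, compute the \emph{trial points}
\begin{equation}\label{chain}
z_1:=T_t\big(r(x_k)+t\sigma\big),\qquad z_{l+1}:=T_t\big(r(z_l)\big)\quad\text{for } l=1,\dots,M-1 .
\end{equation}
In particular, $v_0$ is the first trial point for $\sigma=\one$.
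\end{enumerate}
\item Let $x_{k+1}$ be a point with the smallest value of $f$ among $x_k$ and all trial points.
\item With $\ell_k:=d(x_k,x_{k+1})$ set
\begin{equation}\label{radius}
R_{k+1}:=\begin{cases} R_k/2 & \text{if } \ell_k\le R_k/4 \quad\text{(short step)},\\ 76\,\ell_k & \text{if } \ell_k> R_k/4\quad\text{(long step)}.\end{cases}
\end{equation}
\end{enumerate}
One iteration uses $\cO(1)$ barycentres, $\cO(1)$ geodesic points and $\cO(m)$ distances. Truncating the distances from below, as in $T_t$, is a known safeguard for Weiszfeld steps~\cite{PKH}. Rule~\eqref{radius} is of trust-region type~\cite{CGT}, with steps 1 and 2 in the role of an approximate ball optimisation oracle~\cite{Ball}.

\subsection{Contribution}
All hidden constants below are absolute. The statements on accuracy $\eps$ refer to finding $x\in C$ with $f(x)\le(1+\eps)f^\ast$ with a fixed probability of success.
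\begin{enumerate}
\item In every Hadamard space we obtain
\begin{enumerate}
\item for exact barycentres, the estimate $\E[f(x_k)-f^\ast]\le 2\cdot0.99^k f(x_0)$, and thus accuracy $\eps$ after $\cO(\log\frac1\eps)$ barycentres (Theorem~\ref{thm:exact});
\item the same iteration count for barycentres with a tolerance polynomial in $\eps$ (Theorem~\ref{thm:inexact}).
\end{enumerate}
\item In $\R^n$ we reach accuracy $\eps$ with $\cO(mn\log\frac1\eps)$ arithmetic operations and $\cO(\log\frac1\eps)$ projections onto $C$ (Corollary~\ref{cor:euclid}).
\item On a Hadamard manifold with curvature at least $-\kappa$, and for $C=X$, we reach accuracy $\eps$ with $\cO(m(1+\sqrt\kappa f^\ast)\log^2\frac1\eps)$ exponential and logarithm maps, without a barycentre oracle (Theorem~\ref{thm:riem}).
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}
We refer to~\cite{BacakBook} for the following facts. A \emph{Hadamard space} is a complete geodesic metric space in which
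\begin{equation}\label{cat}
d([x,y]_\lambda,z)^2\le(1-\lambda)d(x,z)^2+\lambda d(y,z)^2-\lambda(1-\lambda)d(x,y)^2
\end{equation}
for all $x,y,z\in X$ and $\lambda\in[0,1]$. Here $[x,y]_\lambda$ is the point at distance $\lambda d(x,y)$ from $x$ on the unique geodesic $[x,y]$. Convexity is understood along geodesics. The functions $r_i$ and $f$ are convex and $1$-Lipschitz, and closed balls $B(x,R)$ are convex. The metric projection $P_C$ is nonexpansive. A continuous convex function with bounded sublevel sets attains its minimum on every nonempty closed convex set. Averaging the triangle inequality over the data gives
\begin{equation}\label{diam}
d(x,y)\le f(x)+f(y)\qquad\forall x,y\in X.
\end{equation}

The first lemma combines the usual majorisation behind the Weiszfeld step~\cite{BeckSabach} with the variance inequality~\cite{Sturm}. It is important for us that $s$ does not have to be the distance vector of a point.

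\begin{lemma}\label{lem:weiszfeld}
Let $s\in\R^m_{++}$ and $b:=\bary(s)$. Then for all $u\in C$
\begin{equation}\label{basic}
f(b)+\frac{W(s)}2\,d(b,u)^2\le f(u)+\frac12\sum_{i=1}^m\frac{w_i}{s_i}\big(s_i-r_i(u)\big)^2 .
\end{equation}
In particular, $d(b,x^\ast)\le\norm{s-r(x^\ast)}_\infty$.
\end{lemma}
\begin{proof}
The point $b$ minimises over $C$ the function
\[
Q(z):=\frac12\sum_i w_i\Big(\frac{r_i(z)^2}{s_i}+s_i\Big)=f(z)+\frac12\sum_i\frac{w_i}{s_i}\big(s_i-r_i(z)\big)^2 .
\]
By~\eqref{cat}, for $\lambda\in(0,1)$,
\[
Q(b)\le Q([b,u]_\lambda)\le(1-\lambda)Q(b)+\lambda Q(u)-\tfrac12W(s)\lambda(1-\lambda)d(b,u)^2 .
\]
Subtracting $Q(b)$, dividing by $\lambda$ and letting $\lambda\downarrow0$ gives $Q(b)+\frac12W(s)d(b,u)^2\le Q(u)$. As $f(b)\le Q(b)$, this proves~\eqref{basic}. For the last claim take $u=x^\ast$ and use $f(b)\ge f^\ast$.
\end{proof}

For $x,u\in X$ we measure the slack in the triangle inequality by
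\[
\beta_i(x,u):=d(x,u)^2-\big(r_i(u)-r_i(x)\big)^2\ge0 .
\]
These numbers are small on average when $f$ is nearly affine on $[x,u]$. Related growth estimates for the median can be found in~\cite{Schotz}.

\begin{lemma}\label{lem:flat}
Let $x\ne u$ and $c:=[x,u]_{1/2}$. Then
\[
\sum_{i=1}^m\frac{w_i\,\beta_i(x,u)}{r_i(x)+d(x,u)}\le 8\Big(\frac{f(x)+f(u)}2-f(c)\Big).
\]
\end{lemma}
\begin{proof}
Let $\mu_i:=\frac12(r_i(x)+r_i(u))$, so that $0<\mu_i\le r_i(x)+d(x,u)$. Inequality~\eqref{cat} reads $r_i(c)^2\le\mu_i^2-\frac14\beta_i(x,u)$. Hence $r_i(c)\le\mu_i-\beta_i(x,u)/(8\mu_i)$. Multiply by $w_i$ and sum over $i$.
\end{proof}

The last lemma of this section explains the sign vectors and the points $v_\nu$ in SEW.

\begin{lemma}\label{lem:sign}
Let $x,u\in X$ with $t:=d(x,u)>0$, and write $\beta_i:=\beta_i(x,u)$.
\begin{itemize}
\item[(a)] If $d(v,u)\le t/2$ and $\sigma=\sgn(r(v)-r(x))$, then $(r_i(x)+t\sigma_i-r_i(u))^2\le3\beta_i$ for all $i$.
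\item[(b)] If $r_j(u)\le r_j(x)$ and $v$ is the point of $[x,a_j]$ at distance $\min\{t,r_j(x)\}$ from $x$, then $d(v,u)^2\le2\beta_j$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Put $e:=\sigma_i(r_i(u)-r_i(x))\le t$. Since $\sigma_i(r_i(v)-r_i(x))\ge0$ and $|r_i(u)-r_i(v)|\le t/2$, we have $e\ge-t/2$. Therefore $0\le t-e\le3(t+e)$, and
\[
(r_i(x)+t\sigma_i-r_i(u))^2=(t-e)^2\le3(t^2-e^2)=3\beta_i .
\]
(b) Put $\rho:=r_j(x)$ and $e:=\rho-r_j(u)\in[0,t]$, so that $\beta_j=t^2-e^2$. If $\rho\le t$, then $v=a_j$ and $d(v,u)^2=(\rho-e)^2\le(t-e)^2\le\beta_j$. Otherwise~\eqref{cat} with $\lambda:=t/\rho$ gives
\[
d(v,u)^2\le(1-\lambda)t^2+\lambda(\rho-e)^2-\lambda(1-\lambda)\rho^2=2t(t-e)-\lambda\beta_j\le2\beta_j. \qedhere
\]
\end{proof}

\section{Hadamard space setting}\label{sec:general}
For $k\ge0$ we denote the gap, the distance to the solution and the best decrease within the current radius by
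\[
\Delta_k:=f(x_k)-f^\ast,\qquad D_k:=d(x_k,x^\ast),\qquad \delta_k:=f(x_k)-\min_{C\cap B(x_k,R_k)}f .
\]
By construction $(\Delta_k)_{k\ge0}$ is nonincreasing. We call $R_k$ \emph{admissible} if $R_k\le80D_k$, and we write $\mathcal F_k$ for the $\sigma$-algebra generated by the random choices made before iteration $k$.

We first isolate two properties of an iteration and show that they make an energy contract. We then verify these properties for SEW and deduce the convergence rates.

\begin{assumption}\label{A1}
Iteration $k$ satisfies
\begin{equation}\label{fejer}
D_{k+1}\le D_k+2R_k .
\end{equation}
Moreover, if $R_k$ is admissible, then with probability at least $1-10^{-3}$, conditionally on $\mathcal F_k$,
\begin{equation}\label{success}
f(x_{k+1})\le f(x_k)-\tfrac{15}{16}\,\delta_k .
\end{equation}
\end{assumption}

\subsection{Preliminary considerations}
For $k\ge0$ let
\[
S_k:=\max\{R_k,D_k\},\qquad \lambda_k:=\frac{S_k}{R_k}\ge1,\qquad \Pi_k:=\lambda_k^2\,\delta_k .
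\]
Convexity of $f$ along $[x_k,y]$ yields
\begin{equation}\label{slope}
f(x_k)-f(y)\le\delta_k\max\Big\{1,\frac{d(x_k,y)}{R_k}\Big\}\qquad\forall y\in C .
\end{equation}
Consequently
\begin{equation}\label{gap}
\Delta_k\le\lambda_k\delta_k\le\Pi_k,\qquad\text{with } \Pi_k=\Delta_k \text{ whenever } D_k\le R_k .
\end{equation}
Set $\chi_k:=1$ if $R_k$ is admissible and $\chi_k:=2^{10}$ otherwise, and define the energy
\[
V_k:=\big(\chi_k\,\Pi_k^{20}\,S_k\big)^{1/21}.
\]
We have $S_k\ge D_k\ge\Delta_k$, and~\eqref{diam} gives $D_0\le R_0=2f(x_0)$. Together with~\eqref{gap} this shows
\begin{equation}\label{Vbounds}
\Delta_k\le V_k\quad\forall k\ge0\qquad\text{and}\qquad V_0\le2^{11/21}f(x_0)\le 2f(x_0).
\end{equation}

\begin{proposition}\label{prop:energy}
If iteration $k$ fulfils Assumption~\ref{A1}, then $\E[V_{k+1}\mid\mathcal F_k]\le0.99\,V_k$.
\end{proposition}
\begin{proof}
By~\eqref{fejer} we have $D_{k+1}\le3S_k$ and $\ell_k\le D_k+D_{k+1}\le4S_k$. Thus~\eqref{radius} gives
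\begin{equation}\label{Sgrowth}
S_{k+1}\le304\,S_k\le2^9S_k .
\end{equation}
We claim that
\begin{equation}\label{Pi}
\Pi_{k+1}\le8\,\Pi_k\ \text{ in any case,}\qquad \Pi_{k+1}\le\tfrac12\Pi_k\ \text{ if~\eqref{success} holds.}
\end{equation}
After a short step we have $B(x_{k+1},R_{k+1})\subseteq B(x_k,R_k)$, and so
\[
\delta_{k+1}\le\delta_k-\big(f(x_k)-f(x_{k+1})\big).
\]
Also $D_{k+1}\le D_k+R_k/4$, whence $\lambda_{k+1}\le\frac52\lambda_k$. This gives~\eqref{Pi} with the factors $\frac{25}4$ and $\frac{25}{64}$.

After a long step with $D_{k+1}\le R_{k+1}$, relation~\eqref{gap} gives $\Pi_{k+1}=\Delta_{k+1}\le\Delta_k\le\Pi_k$. If~\eqref{success} holds, then even
\[
\Pi_{k+1}\le\big(\lambda_k-\tfrac{15}{16}\big)\delta_k\le\tfrac4{15}\lambda_k^2\delta_k=\tfrac4{15}\Pi_k .
\]
After a long step with $D_{k+1}>R_{k+1}$, we have $\lambda_{k+1}\le3\lambda_kR_k/(76\ell_k)$. Since $B(x_{k+1},R_{k+1})\subseteq B(x_k,77\ell_k)$, inequality~\eqref{slope} gives $\delta_{k+1}\le77\delta_k\ell_k/R_k$. Hence
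\[
\Pi_{k+1}\le\frac{9\cdot77}{76^2}\,\frac{R_k}{\ell_k}\,\Pi_k\le\frac{36\cdot77}{76^2}\,\Pi_k\le\frac12\Pi_k ,
\]
and~\eqref{Pi} is proved.

Suppose that $R_k$ is admissible. By~\eqref{Sgrowth} and~\eqref{Pi} we always have $V_{k+1}^{21}\le2^{10+60+9}V_k^{21}$, and under~\eqref{success} we have $V_{k+1}^{21}\le2^{10-20+9}V_k^{21}$. Therefore
\[
\E[V_{k+1}\mid\mathcal F_k]\le\big(2^{-1/21}+10^{-3}\cdot2^{79/21}\big)V_k\le(0.968+0.016)V_k\le0.99\,V_k .
\]

Suppose now that $D_k<R_k/80$, so that $S_k=R_k$ and $\chi_k=2^{10}$. After either kind of step $D_{k+1}\le D_k+\ell_k\le R_{k+1}$. Thus $S_{k+1}=R_{k+1}$ and $\Pi_{k+1}=\Delta_{k+1}\le\Pi_k$. After a short step we have $S_{k+1}=S_k/2$. After a long step we have $D_k<\ell_k/20$, hence $D_{k+1}\ge\frac{19}{20}\ell_k=R_{k+1}/80$ and $\chi_{k+1}=1$. In view of~\eqref{Sgrowth}, both cases give $V_{k+1}\le2^{-1/21}V_k$.
\end{proof}

\subsection{Fulfilment of the assumption}
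We begin with an estimate that holds for every tolerance $\eta$.

\begin{lemma}\label{lem:bounded}
Every vector $s$ passed to $\bary_\eta$ in iteration $k$, and every trial point $z$ of this iteration, satisfy
\[
\norm{s-r(x^\ast)}_\infty\le D_k+R_k+M\eta\qquad\text{and}\qquad d(z,x^\ast)\le D_k+R_k+M\eta .
\]
\end{lemma}
\begin{proof}
For $s=\max\{\hat s,\tau^2t\one\}$ we have $\norm{s-r(x^\ast)}_\infty\le\max\{\norm{\hat s-r(x^\ast)}_\infty,\tau^2t\}$, because $r(x^\ast)\ge0$. Furthermore, $t\le R_k$,
\[
\norm{r(x_k)+t\sigma-r(x^\ast)}_\infty\le D_k+R_k\qquad\text{and}\qquad\norm{r(z_l)-r(x^\ast)}_\infty\le d(z_l,x^\ast).
\]
By the last claim of Lemma~\ref{lem:weiszfeld} and induction along~\eqref{chain}, the vector $s$ that produces $z_l$ satisfies $\norm{s-r(x^\ast)}_\infty\le D_k+R_k+(l-1)\eta$, and $d(z_l,x^\ast)\le D_k+R_k+l\eta$.
\end{proof}

\begin{proposition}\label{prop:search}
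If $M\eta\le\delta_k$, then iteration $k$ of SEW fulfils Assumption~\ref{A1}.
\end{proposition}
\begin{proof}
Since $\delta_k\le R_k$, inequality~\eqref{fejer} follows from Lemma~\ref{lem:bounded}. For the second property we condition on $\mathcal F_k$ and write $x,R,\delta$ for $x_k,R_k,\delta_k$. Let $R$ be admissible. We may assume $\delta>0$, since otherwise~\eqref{success} is trivial.

\medskip\noindent\emph{Step 1: a comparison point.}
There is a minimiser $\bar u$ of $f$ on $C\cap B(x,R)$ with
\[
L:=d(x,\bar u)\in[R/80,R].
\]
Indeed, if $D_k\le R$ we take $\bar u=x^\ast$. Otherwise let $y$ be any minimiser on $C\cap B(x,R)$. Then $f\le f(y)$ on $[y,x^\ast]$, and we take a point of this geodesic at distance $R$ from $x$.

As $(1-\tau)^{600}\le e^{-600/128}<(1-\tau)/80$, one of the values $t$ used by SEW satisfies
\[
(1-2\tau)L\le t\le(1-\tau)L .
\]
We fix this $t$ and let $u$ be the point of $[x,\bar u]$ with $d(x,u)=t$. By convexity, $f(u)\le f(x)-(1-2\tau)\delta$. We call a point $z$ \emph{good} if
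\[
f(z)\le f(u)+6\tau\delta .
\]
Because $8\tau=\frac1{16}$, inequality~\eqref{success} holds as soon as one trial point is good.

Put
\[
\omega_i:=\frac{w_i}{r_i(x)+t},\qquad\Omega:=\sum_i\omega_i,\qquad\beta_i:=\beta_i(x,u),\qquad\phi:=\tau^2t .
\]
On $[x,\bar u]$ the values of $f$ lie between $f(x)-\delta$ and $f(x)$. Lemma~\ref{lem:flat} therefore gives
\begin{equation}\label{flat}
\sum_i\omega_i\beta_i\le8\delta\qquad\text{and}\qquad\sum_i\frac{w_i\,\beta_i(x,\bar u)}{r_i(x)+L}\le4\delta .
\end{equation}
Let $J:=\{i: r_i(u)<\phi\}$. For $i\in J$ we have $|r_i(x)-t|<\phi$ and $|r_i(\bar u)-(L-t)|<\phi$, where $2\phi\le\tau L$. Hence $r_i(x)\le L$ and
\[
|r_i(x)-r_i(\bar u)|\le 2t-L+2\phi\le(1-\tau)L ,
\]
so that $\beta_i(x,\bar u)\ge\tau L^2$. The second inequality in~\eqref{flat} yields $\sum_{i\in J}w_i\le8\delta/(\tau L)$, and thus
\begin{equation}\label{floor}
\frac\phi2\sum_{i\in J}w_i\le4\tau\delta .
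\end{equation}

\medskip\noindent\emph{Step 2: one application of $T_t$.}
Let $\hat s\in\R^m$ satisfy $\norm{\hat s-r(u)}_\infty\le2t$, and put
\[
s:=\max\{\hat s,\phi\one\},\qquad W:=W(s),\qquad E:=\frac1W\sum_i\frac{w_i}{s_i}\big(\hat s_i-r_i(u)\big)^2\le4t^2 .
\]
We claim that
\begin{equation}\label{onestep}
z:=T_t(\hat s)\ \text{ is good,}\qquad\text{or}\qquad d(z,u)^2\le E-\frac{\tau\delta}W .
\end{equation}
We have $|s_i-r_i(u)|\le|\hat s_i-r_i(u)|$ unless $s_i=\phi$ and $i\in J$. In that exceptional case $(s_i-r_i(u))^2/s_i\le\phi$. For $b:=\bary(s)$, inequalities~\eqref{basic} and~\eqref{floor} thus give
\[
f(b)+\frac W2d(b,u)^2\le f(u)+\frac W2E+4\tau\delta .
\]
Note that $\eta\le\delta/M\le\tau^3\delta/5\le t$, where we used $\delta\le L\le2t$. If $z$ is not good, then $f(b)\ge f(z)-\eta>f(u)+5\tau\delta$. It follows that $d(b,u)^2\le E-2\tau\delta/W$, and in particular $d(b,u)\le2t$. Therefore
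\[
d(z,u)^2\le\big(d(b,u)+\eta\big)^2\le E-\frac{2\tau\delta}W+5t\eta .
\]
Finally, $W\le1/\phi$ implies $5t\eta\le\tau^3t\delta\le\tau\delta/W$, which proves~\eqref{onestep}.

We also compare the weights. From $s_i\ge r_i(x)-3t$ and $s_i\ge\tau^2t$ we get $r_i(x)+t\le s_i+4t\le5\tau^{-2}s_i$. This means
\begin{equation}\label{weights}
\frac{w_i}{s_i}\le5\tau^{-2}\omega_i\quad\text{for all } i,\qquad\text{and hence}\qquad W\le5\tau^{-2}\Omega .
\end{equation}
Both~\eqref{onestep} and~\eqref{weights} apply to $\hat s=r(x)+t\sigma$ for every $\sigma\in\{\pm1\}^m$.

\medskip\noindent\emph{Step 3: finding the signs.}
For $\sigma\in\{\pm1\}^m$ let
\[
H(\sigma):=\sum_i\omega_i\big(r_i(x)+t\sigma_i-r_i(u)\big)^2 .
\]
We show that, with probability at least $1-10^{-3}$, the point $v_0$ is good or SEW uses a sign vector with
\begin{equation}\label{goodsign}
H(\sigma)\le512\,\delta .
\end{equation}
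By Lemma~\ref{lem:sign}(a) and~\eqref{flat}, any $v_\nu$ with $d(v_\nu,u)\le t/2$ produces a sign vector with $H(\sigma)\le24\delta$. Consider the index set
\[
A:=\{j : r_j(u)\le r_j(x)\ \text{ and }\ \beta_j\le t^2/8\}.
\]
If $\sum_{j\in A}\omega_j\ge\Omega/32$, then some $j_\nu$ lies in $A$ with probability at least $1-(31/32)^{224}\ge1-e^{-7}>1-10^{-3}$. For such an index Lemma~\ref{lem:sign}(b) gives $d(v_\nu,u)\le t/2$, as required.

Now let $\sum_{j\in A}\omega_j<\Omega/32$. The square $(r_i(x)+t-r_i(u))^2$ is always at most $4t^2$. It is at most $\beta_i$ if $r_i(u)>r_i(x)$, and at most $32\beta_i$ if $\beta_i>t^2/8$. So it is at most $32\beta_i$ for all $i\notin A$, and~\eqref{flat} gives
\[
H(\one)\le256\,\delta+\tfrac18\Omega t^2 .
\]
If $\frac18\Omega t^2\le256\delta$, then $\sigma=\one$ satisfies~\eqref{goodsign}. Otherwise $H(\one)\le\frac14\Omega t^2$. For $\hat s=r(x)+t\one$ we have $s=\hat s$, $W=\Omega$ and $E=H(\one)/\Omega\le t^2/4$. By~\eqref{onestep}, $v_0$ is good or $d(v_0,u)\le t/2$. This completes Step 3.

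\medskip\noindent\emph{Step 4: the Weiszfeld steps.}
Let $\sigma$ satisfy~\eqref{goodsign}, and suppose that none of the corresponding points $z_1,\dots,z_M$ is good. For $\hat s=r(x)+t\sigma$ we have $s_i\le r_i(x)+t$, and hence $W\ge\Omega$. From~\eqref{onestep} and~\eqref{weights} we obtain
\[
d(z_1,u)\le2t\qquad\text{and}\qquad d(z_1,u)^2\le\frac{5\tau^{-2}H(\sigma)}\Omega\le\frac{2560\,\tau^{-2}\delta}\Omega .
\]
If $d(z_l,u)\le2t$, then Step 2 applies to $\hat s=r(z_l)$, with $E\le d(z_l,u)^2$. By induction,
\[
d(z_{l+1},u)^2\le d(z_l,u)^2-\frac{\tau^3\delta}{5\Omega}\qquad\text{for } l=1,\dots,M-1 .
\]
Summing these inequalities gives $M-1\le12800\,\tau^{-5}$, which contradicts $M=2^{14}\tau^{-5}$. Thus one of the trial points is good.
\end{proof}

\subsection{Convergence results}
We treat exact barycentres first.

\begin{theorem}\label{thm:exact}
Let $(x_k)_{k\ge0}$ be generated by SEW with $\eta=0$ from an arbitrary $x_0\in C$. Then
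\[
\E[f(x_k)-f^\ast]\le2\cdot0.99^k\,f(x_0)\qquad\forall k\ge0 .
\]
Suppose in addition that $x_0=P_C(a_j)$, where $j$ is drawn with probabilities $w_1,\dots,w_m$. Then for $\eps,\gamma\in(0,1)$ and $K:=\lceil100\log\frac4{\eps\gamma}\rceil$ we have $f(x_K)\le(1+\eps)f^\ast$ with probability at least $1-\gamma$. Computing $x_K$ from $x_0$ takes $\cO(K)$ barycentres, $\cO(K)$ geodesic points and $\cO(mK)$ distances.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:search} and~\ref{prop:energy} we have $\E[V_k]\le0.99^kV_0$, and the first claim follows from~\eqref{Vbounds}. For the random starting point, nonexpansiveness of $P_C$ gives $f(x_0)-f^\ast\le d(x_0,x^\ast)\le r_j(x^\ast)$, so that
\begin{equation}\label{start}
\E[f(x_0)-f^\ast]\le f^\ast .
\end{equation}
Hence $\E[f(x_K)-f^\ast]\le4e^{-K/100}f^\ast\le\eps\gamma f^\ast$, and Markov's inequality applies.
\end{proof}

\begin{corollary}\label{cor:euclid}
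Let $X=\R^n$ and $\eps,\gamma\in(0,1)$. A point $x\in C$ with $f(x)\le(1+\eps)f^\ast$ can be found with probability at least $1-\gamma$ using $\cO(mn\log\frac4{\eps\gamma})$ arithmetic operations, including square roots, and $\cO(\log\frac4{\eps\gamma})$ projections onto $C$.
\end{corollary}
\begin{proof}
Here $\bary(s)=P_C\big(W(s)^{-1}\sum_i(w_i/s_i)a_i\big)$, and a distance or a geodesic point costs $\cO(n)$ operations.
\end{proof}

Next we allow errors in the barycentres.

\begin{theorem}\label{thm:inexact}
Let $x_0\in C$, $\eps,\gamma\in(0,1)$,
\[
K:=\Big\lceil100\log\frac2{\eps\gamma}\Big\rceil\qquad\text{and}\qquad 0\le\eta\le\frac{\eps f(x_0)}{2^KM}.
\]
Then SEW satisfies $f(x_K)-f^\ast\le\eps f(x_0)$ with probability at least $1-\gamma$.
\end{theorem}
\begin{proof}
By~\eqref{diam} we have $D_k\le2f(x_0)=R_0$, and by~\eqref{radius} we have $R_k\ge2^{-k}R_0$. Thus $\lambda_k\le2^k$. If $k<K$ and $\Delta_k>\eps f(x_0)$, then~\eqref{gap} gives $\delta_k\ge2^{-k}\Delta_k\ge M\eta$, so Proposition~\ref{prop:search} applies.

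Let $U_k:=V_k$ if $\Delta_k>\eps f(x_0)$, and $U_k:=0$ otherwise. Since $(\Delta_k)_{k\ge0}$ is nonincreasing, Proposition~\ref{prop:energy} yields $\E[U_{k+1}\mid\mathcal F_k]\le0.99\,U_k$ for all $k<K$. With~\eqref{Vbounds} we conclude that
\[
\mathbb P\big(\Delta_K>\eps f(x_0)\big)\le\frac{\E[U_K]}{\eps f(x_0)}\le\frac{2\cdot0.99^K}\eps\le\gamma. \qedhere
\]
\end{proof}

\begin{remark}
The constants were chosen to keep the proofs short, and $M$ is far too large for a literal implementation. The results concern the asymptotic complexity and its uniformity over all spaces and all data. Operations on real numbers are counted at unit cost, and we do not claim a matching lower bound.
\end{remark}

\section{Riemannian setting}\label{sec:riem}
From now on $C=X$ is a complete, simply connected Riemannian manifold with sectional curvature in $[-\kappa,0]$, where $\kappa\ge0$ is known. We count evaluations of the maps $\exp_y$ and $\log_y:=\exp_y^{-1}$. A distance or a geodesic point requires at most two of them, so it remains to bound the cost of the barycentres.

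\subsection{Preliminary considerations}
Let $p\in\R^m_{+}$ with $\sum_ip_i=1$, and set
\[
q(y):=\frac12\sum_ip_i\,r_i(y)^2,\qquad g(y):=\sum_ip_i\,r_i(y),\qquad b:=\argmin_X q .
\]
Then $\grad q(y)=-\sum_ip_i\log_ya_i$, and so $\norm{\grad q(y)}\le g(y)$. By the Hessian comparison theorem~\cite{Petersen}, the eigenvalues of $\Hess\frac12r_i^2$ lie between $1$ and $\sqrt\kappa\,r_i\coth(\sqrt\kappa\,r_i)\le1+\sqrt\kappa\,r_i$. Hence the eigenvalues of $\Hess q(y)$ lie in $[1,1+\sqrt\kappa\,g(y)]$. The lower bound implies
\begin{equation}\label{PL}
\tfrac12d(y,b)^2\le q(y)-q(b)\le\tfrac12\norm{\grad q(y)}^2\qquad\forall y\in X .
\end{equation}
Linear convergence of gradient descent for barycentres is well known~\cite{ATV}. We include a short proof, since we need a rate in terms of $g$ instead of the diameter of the data.

\begin{lemma}\label{lem:gd}
Let $y_0\in X$, $G:=g(y_0)$, $\zeta:=1+6\sqrt\kappa\,G$ and $y_{l+1}:=\exp_{y_l}(-\zeta^{-1}\grad q(y_l))$ for $l\ge0$. Then $d(y_l,b)^2\le(1-\zeta^{-1})^l\,G^2$ for all $l\ge0$.
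\end{lemma}
\begin{proof}
By~\eqref{PL} we have $q(y_0)-q(b)\le\frac12G^2$. Suppose that $q(y_l)\le q(y_0)$. Then $y_0$ and $y_l$ both lie in $B(b,G)$, and since $g$ is $1$-Lipschitz, $g(y_l)\le3G$. The step from $y_l$ therefore has length at most $3G$, and $g\le6G$ along it. Consequently the Hessian of $q$ is bounded by $\zeta$ along the step, and
\[
q(y_{l+1})\le q(y_l)-\frac1{2\zeta}\norm{\grad q(y_l)}^2\le q(y_l)-\frac1\zeta\big(q(y_l)-q(b)\big).
\]
The claim follows by induction and~\eqref{PL}.
\end{proof}

\subsection{Convergence results}

\begin{theorem}\label{thm:riem}
Let $\eps,\gamma\in(0,1)$. There is a randomised algorithm which, with probability at least $1-\gamma$, returns a point $x\in X$ with $f(x)\le(1+\eps)f^\ast$ after
\[
\cO\Big(m\,\big(1+\sqrt\kappa\,f^\ast\big)\log^2\frac2{\eps\gamma}\Big)
\]
evaluations of exponential and logarithm maps and vector operations in tangent spaces.
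\end{theorem}
\begin{proof}
Draw $\lceil\log_2\frac2\gamma\rceil$ data points independently with probabilities $w_1,\dots,w_m$, and let $x_0$ be one with the smallest value of $f$. By~\eqref{start} and Markov's inequality, $F:=f(x_0)\le3f^\ast$ with probability at least $1-\gamma/2$.

We run SEW as in Theorem~\ref{thm:inexact}, with $\eps/3$ and $\gamma/2$ in place of $\eps$ and $\gamma$, and with the largest tolerance $\eta$ allowed there. With probability at least $1-\gamma$ we then have both $F\le3f^\ast$ and $f(x_K)\le(1+\eps)f^\ast$. Moreover,
\[
K=\cO\Big(\log\frac2{\eps\gamma}\Big),\qquad M\eta\le F,\qquad\log\frac F\eta=\cO(K).
\]

We compute each $\bary_\eta(s)$ by Lemma~\ref{lem:gd}, with $p_i:=w_i/(s_iW(s))$ and $y_0:=x_0$. By~\eqref{diam} we have $D_k\le2F$ and $\ell_k\le2F$, and hence $R_k\le152F$ for all $k$. Lemma~\ref{lem:bounded} gives
\[
\norm{s-r(x_0)}_\infty\le D_0+D_k+R_k+M\eta\le157F .
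\]
The inequality between the harmonic and the arithmetic mean yields $\sum_ip_is_i=1/W(s)\le\sum_iw_is_i$. Therefore
\[
G=\sum_ip_i\,r_i(x_0)\le\sum_iw_is_i+157F\le315F .
\]
So $\cO((1+\sqrt\kappa F)K)$ gradient steps reach the tolerance $\eta$, and each of them uses $m$ logarithms and one exponential. SEW requires $\cO(K)$ barycentres, and their cost dominates that of all other operations.
\end{proof}

\begin{remark}
In hyperbolic space of dimension $n$ each of these operations takes $\cO(n)$ arithmetic operations and evaluations of elementary functions. For a fixed probability of success the total is $\cO(mn(1+f^\ast)\log^2\frac1\eps)$. In contrast to~\cite{HNW}, no linear systems are solved and the number of passes over the data does not grow with $m$. The diameter of the data is also replaced by the mean distance $f^\ast$.

The positive definite matrices with the affine-invariant metric have curvature bounded below by an absolute constant. There Theorem~\ref{thm:riem} gives the median after $\cO(m(1+f^\ast)\log^2\frac1\eps)$ matrix products and symmetric eigendecompositions.
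\end{remark}

\end{document}
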